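\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand{\bC}{\mathbb C}\newcommand{\bF}{\mathbb F}\newcommand{\bK}{\mathbb K}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\hh}{\widehat h}\newcommand{\Kb}{\overline K}
\newcommand{\bG}{\mathbf G}\newcommand{\bA}{\mathbf A}\newcommand{\bS}{\mathbf S}
\newcommand{\bx}{\mathbf x}\newcommand{\bw}{\mathbf w}\newcommand{\ft}{\mathfrak t}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}\newcommand{\tl}{\widetilde\lambda}\newcommand{\tp}{\widetilde\pi}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\vol}{vol}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
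\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Zilber--Pink plus Geometric Bogomolov}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a subvariety of a semi-abelian variety over a function field of characteristic zero. Suppose that $X$ has dense sets of points arbitrarily close, in geometric canonical height, to subgroups of dimension at most $s$. We show that $X$ has codimension at most $s$ in a special subvariety $\overline{X+S}$, where $S$ is a subgroup. Translation by a group of finite rank is also treated. The case $s=0$ is Liu's ``Mordell--Lang plus geometric Bogomolov'' theorem.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Over a function field of characteristic zero, Liu \cite{Liu26} determined the subvarieties of a semi-abelian variety that are densely approximated by a group of finite rank. Here that group is replaced by its sum with the union of all algebraic subgroups of dimension at most $s$. The resulting theorem joins the Zilber--Pink problem to the geometric Bogomolov conjecture. It requires no non-degeneracy of the subvariety, no bound on the heights of the points, and no condition on the constant part of the ambient group.

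\subsection{Semi-abelian varieties and heights}

We keep the setting of \cite{Liu26}. Thus $k$ is algebraically closed of characteristic zero, and $K$ is the function field of a polarized normal projective $k$-variety of positive dimension. Let
\[
1\longrightarrow T\longrightarrow G\xrightarrow{\pi}A\longrightarrow0
\]
be a semi-abelian variety over $\Kb$, with canonical height $\hh=\hh_M+\hh_N\circ\pi$. Here $M$ is the boundary bundle of a standard compactification and $N$ is symmetric and ample on $A$. The function $\hh^{1/2}$ is subadditive. A homomorphism increases heights by at most a constant factor. If its kernel is finite, it also decreases them by at most a constant factor \cite[\S2.1]{Liu26}.

Let $\Gamma\subset G(\Kb)$ be the division group of a finitely generated group. For $\epsilon>0$ and an integer $s\geq0$, put
\[
B_\epsilon=\{z\in G(\Kb):\hh(z)<\epsilon\},\qquad
\Gamma_\epsilon=\Gamma+B_\epsilon,\qquad
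\Sigma_s=\bigcup_{\dim H\leq s}H(\Kb),
\]
where $H$ runs through the semi-abelian subvarieties of $G$.

Let $Z\subset G$ be a subvariety, and let $q$ be the quotient map by its connected stabilizer. Following Liu, we call $Z$ \emph{$\Gamma$-special} if $q(Z)=q(\gamma)+j(Y_{\Kb})$, where $\gamma\in\Gamma$, $Y$ is a subvariety of a semi-abelian variety over $k$, and $j$ is a homomorphism with finite kernel. When $\Gamma$ is the torsion group, we say \emph{special}. By the geometric Bogomolov theorem of Luo and Yu \cite[Theorem~1.1]{LY25}, $Z$ is special if and only if $Z\cap B_\epsilon$ is dense in $Z$ for all $\epsilon>0$.

\subsection{The main theorem}

For a subvariety $X\subset G$ and a semi-abelian subvariety $S\subset G$, put
\[
\delta_X(S)=\dim\overline{X+S}-\dim X.
\]

\begin{theorem}\label{thm:main}
Suppose that $X\cap(\Sigma_s+\Gamma_\epsilon)$ is Zariski dense in $X$ for every $\epsilon>0$. Then there is a semi-abelian subvariety $S$ with $\delta_X(S)\leq s$ such that $\overline{X+S}$ is a translate of a special subvariety. If $s=0$, or if $\Gamma$ is the torsion group, $S$ can be chosen so that $\overline{X+S}$ is $\Gamma$-special.
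\end{theorem}

For $s=0$ we have $\overline{X+S}=X$, and this is the main implication of \cite[Theorem~1.1]{Liu26}. Taking $s=\operatorname{codim}X-1$ gives a statement of Zilber--Pink type. For example, let $G$ be an abelian variety with trivial $\Kb/k$-trace, and let $X$ lie in no proper torsion coset. Then, for some $\epsilon>0$, the points of $X$ within $B_\epsilon$ of a subgroup of codimension greater than $\dim X$ are not dense.

When $G$ is \emph{almost split}, meaning isogenous to $T\times A$, one subgroup accounts for the density, and we obtain an equivalence for every $s$.

\begin{theorem}\label{thm:split}
Let $G$ be almost split, and let $\Gamma$ be stable under $\End(G)$. The following are equivalent.
\begin{enumerate}
\item $X\cap(\Sigma_s+\Gamma_\epsilon)$ is Zariski dense in $X$ for every $\epsilon>0$.
\item There is a semi-abelian subvariety $H$ with $\dim H\leq s$ such that $\overline{X+H}$ is $\Gamma$-special.
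\end{enumerate}
\end{theorem}

Neither hypothesis of Theorem~\ref{thm:split} can be dropped; see \S\ref{sec:examples}. The method also gives a height inequality in which the error need not be small. Fix a canonical height on each quotient of $G$.

\begin{theorem}\label{thm:ineq}
Given $X$, $s$ and $\epsilon>0$, there are a dense open subset $X^\circ\subset X$, a constant $C$, and semi-abelian subvarieties $S_1,\dots,S_r$ with $\delta_X(S_j)\leq s$, such that
\[
\min_j\hh(x\bmod S_j)\leq C\,\hh(z)+\epsilon
\]
whenever $x\in X^\circ(\Kb)$, $z\in G(\Kb)$ and $x-z\in\Sigma_s$.
\end{theorem}

Theorem~\ref{thm:main} has the usual consequence for the whole intersection.

\begin{corollary}\label{cor:finite}
For some $\epsilon_0>0$, the set $X\cap(\Sigma_s+\Gamma_{\epsilon_0})$ lies in a finite union of subvarieties of $X$, each of which satisfies the conclusion of Theorem~\ref{thm:main}.
\end{corollary}

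None of the constants is effective, and the proof is confined to characteristic zero.

\subsection{Related results}

Over number fields, Mordell--Lang plus Bogomolov is due to Poonen \cite{Poo99}, Zhang \cite{Zha00} and R\'emond \cite{Rem03}. The geometric Bogomolov conjecture was proved for abelian varieties in \cite{CGHX21,XY22} and for semi-abelian varieties in \cite{LY25}. We use \cite{LY25} and several lemmas of \cite{Liu26}, but not the Vojta inequality proved there.

The study of intersections with the union of the subgroups of a given dimension goes back to Bombieri--Masser--Zannier \cite{BMZ99}, Zilber \cite{Zil02} and Pink \cite{Pin05}. Over $\overline\bQ$, height bounds for non-degenerate subvarieties were obtained by R\'emond \cite{Rem09}, Habegger \cite{Hab09} and K\"uhne \cite{Kuh20}. Viada \cite{Via09} and Maurin \cite{Mau11} proved non-density results that allow errors of small height, under non-degeneracy or bounded-height hypotheses. OpenAI \cite{OAI26} proved the Zilber--Pink conjecture for abelian varieties over $\overline\bQ$. Barroero--Dill \cite{BD22} and Dill--Ottolini \cite{DO26} reduce the complex abelian and semi-abelian cases to $\overline\bQ$, and the introduction of \cite{DO26} reports announced proofs for all mixed Shimura varieties. These results concern exact intersections or arithmetic heights. A geometric height has no Northcott property, and it vanishes on all constant points.

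The closest earlier argument is that of \cite{OAI26}, whose auxiliary sequence theorem already treats approximate relations on abelian varieties over $\overline\bQ$. The following devices used below appear there: the separation of a sequence into height scales, the limiting real projector, the reduction to a minimal quotient, a product form of Ax's theorem \cite{Ax72}, and auxiliary varieties with fields of definition of bounded degree. The underlying Diophantine method is that of Vojta, Faltings \cite{Fal91} and R\'emond \cite{Rem05}. The different scalings of toric and abelian heights come from \cite{Voj96,Rem03}.

We add three things. The Vojta inequality is proved over two systems of coefficient rings, one of which supplies the missing Northcott property while the other deals with constant subvarieties. A local Kodaira--Spencer estimate takes the place of equidistribution. Finally, a mass estimate controls the toric directions uniformly in the scales.

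\subsection{Plan of proof}

A generic sequence on $X$ has images in finitely many quotients $G_i$ with heights of orders $1=h_0,h_1,\dots,h_m$, each negligible beside the next. After rescaling, closeness to subgroups becomes a linear relation between these images. In Section~\ref{sec:heights} we construct the relation and reduce to the case where it is non-degenerate. The task is then to show that all the rescaled heights tend to zero.

Section~\ref{sec:tangent} converts non-degeneracy into lower bounds for integrals over products of subvarieties. Section~\ref{sec:vojta} shows that a divisor of large volume on such a product has almost nonnegative height at our point. Section~\ref{sec:volumes} combines the two, twice. The first application settles the case where $G_0$ is constant. The second shows that the image in $G_0$ always lies in a translate of a constant subgroup. In Section~\ref{sec:proof} we remove that translation by taking differences of several copies of the sequence, and deduce the theorems.

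\subsection{Notation and terminology}

Subvarieties are closed and integral. From now on a \emph{subgroup} of a semi-abelian variety means a semi-abelian subvariety. There are countably many, and extending an algebraically closed ground field creates no new ones. Tangent spaces are identified with subspaces of the Lie algebra, and Hermitian forms with real $(1,1)$-forms. For divisor classes, $D\leq D'$ means that $D'-D$ is pseudoeffective.

\section{Heights and relations}\label{sec:heights}

\subsection{Sequences}

Let $\cU$ be a nonprincipal ultrafilter on a countable set of indices $n$. Points, scales and auxiliary objects depend on $n$, which we usually omit. Objects called \emph{fixed} do not. Assertions are meant for $\cU$-almost all $n$, and limits and the symbols $O,o$ are taken along $\cU$. We write $a\gtrsim b$ for $b=O(a)$, and $O_n$ when the constant may depend on $n$.

Let $\bK$ be the ultrapower of $\Kb$. A sequence of points is a $\bK$-point, and a subvariety over $\bK$ is a sequence of subvarieties of bounded degree. The \emph{locus} of a point over an algebraically closed subfield of $\bK$ is the smallest subvariety over that field containing it. A point is \emph{generic} in $X$ if its locus over $\Kb$ is $X$.

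\begin{lemma}[Liu]\label{lem:cauchy}
Let $X$ have finite stabilizer, and let $x$ be generic in $X$. Suppose that for each $\epsilon>0$ there is $I\in\cU$ with $\hh(x_n-x_{n'})<\epsilon$ for all $n,n'\in I$. Then $X=a+Y_{\Kb}$, where $a$ is a fixed point and $Y$ is a $k$-subvariety of a constant subgroup, and $\hh(x-a)\to0$.
\end{lemma}

\begin{proof}
For $I\in\cU$, the points $x_n$ with $n\in I$ are dense in $X$. So, for every $r$, the image of $X^r$ under $(y_j)\mapsto(y_j-y_1)_{j\geq2}$ has dense small points. By \cite[Lemma~3.4]{Liu26}, this gives $X=a+Y_{\Kb}$. By \cite[Lemma~3.5]{Liu26}, there are $r$ and $C$ such that $\hh(y_1)\leq C\sum_j\hh(y_j-y_1)$ on a dense open subset of $Y^r$. For almost all $n\in I$, this subset contains a tuple $(x_n-a,x_{n_2}-a,\dots,x_{n_r}-a)$ with all $n_j\in I$.
\end{proof}

\subsection{Local heights}\label{sec:local}

Until the end of \S\ref{sec:copies}, we assume that $k$ is countable and $K$ is finite over $k(t)$. We enlarge $K$ when convenient. We write $\int dv$ for the normalized sum over places, and $h$ for the projective height, with $h(t)=1$. After a choice of embedding $k\to\bC$, a variety over $K$ has complex fibers. We index them by $t$, which then denotes a point of the base curve. All but countably many fibers arise from embeddings $\Kb\to\bC$.

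Put $\ft=X_*(T)\otimes\bR$, with the $\ell^1$ norm. At each place, and on each good complex fiber, $\log|\cdot|:T\to\ft$ extends to a canonical homomorphism $\lambda:G\to\ft$, which is functorial in $G$ \cite[\S2]{Voj96}. One has $\hh_M(x)=\int|\lambda_v(x)|\,dv$. Each $\lambda_v(x)$ is a rational vector, by the rationality of N\'eron's local symbols.

For a tuple $f=(f_\alpha)$, put $\ell_f=\log\max|f_\alpha|$. Embed $A$ in projective space by a power of $N$, so that duplication is given by quartic forms without common zero. Let $\widehat\ell_z$ be the canonical version of $\ell_z$, for homogeneous coordinates $z$ on $A$. A character $\chi$ of $T$ determines an algebraically trivial bundle on $A$, its \emph{extension class}. Writing this bundle as a difference of very ample bundles gives tuples $a_\chi,b_\chi$ of functions on $G$. By Tate's telescoping argument, there is a fixed tuple $\mathbf b=(1,b_1,\dots)$ in $K$ such that
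\begin{equation}\label{eq:tate}
\widehat\ell_z=\ell_z+O(\beta),\qquad
\chi\lambda=2^{-j}(\ell_{a_\chi}-\ell_{b_\chi})\circ[2^j]+O(2^{-j}\beta)
\end{equation}
for all $j\geq0$ and all $\chi$ in a basis. Here $\beta=\ell_{\mathbf b}$ at the places and $\beta=1+\ell_{\mathbf b}$ on the complex fibers. Denote this approximation to $\lambda$ by $\lambda^{(j)}$. If $G$ is constant, we choose all these data over $k$.

Over a disc in the base, choose a holomorphic frame of $\Lie G$ extending the constant frame of $\Lie T$, and let $\Pi(t)$ be a period matrix. Write a logarithm of a point as $z=\Pi(t)b+\lambda$, with $b$ real and $\lambda\in\ft$. The complex-linear map $\Lie G_t\to\ft_\bC$ with real part $\lambda$ gives a functorial splitting
\begin{equation}\label{eq:split}
\Lie G_t=\ft_\bC\oplus\Lie A_t.
\end{equation}
The Betti differential
\[
\nabla=dz-\Pi'(t)b\,dt=\Pi(t)\,db+d\lambda
\]
is a $(1,0)$-form on the total space with values in $\Lie G$. It is the identity on the fibers, and its toric component is $2\partial\lambda$. Using the polarization, identify the extension class of $\chi\in\ft^*$ with a point $p(\chi)\in A(\Kb)\otimes\bR$. With suitable normalizations, the curvatures of the canonical metrics are
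\begin{equation}\label{eq:curv}
dd^c\,\widehat\ell_{\pi(y)}=|\nabla\pi(y)|^2,\qquad
dd^c\,\chi\lambda(y)=2\operatorname{Re}\langle\nabla\pi(y),\nabla p(\chi)\rangle.
\end{equation}
The first is the Betti form \cite[\S2]{CGHX21}. The second follows by polarizing the first.

Let $\kappa_t:\Lie G_t\to\Lie G_t$ be the antilinear part of the real-linear map $z\mapsto\Pi'(t)b$. It is functorial and vanishes on $\ft_\bC$. On an abelian variety it is the Kodaira--Spencer map. If $A$ is constant, it takes values in $\ft_\bC$, and $\chi\kappa_t$ is, up to sign, the derivative in $t$ of the extension class of $\chi$.

\subsection{Scaled points and relations}\label{sec:relations}

Let $G_0,\dots,G_m$ be fixed semi-abelian varieties, possibly zero. Put $\bG=\prod G_i$, with abelian quotient $\bA=\prod A_i$, and let $\ft$ now refer to $\bG$. A \emph{scaled point} is a point $\bx=(x_i)\in\bG(\bK)$ together with powers $h_i$ of $4$ such that
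\[
h_0=1,\qquad h_i=o(h_{i+1}),\qquad \hh(x_i)=O(h_i).
\]
It is \emph{negligible} if $\hh(x_i)=o(h_i)$ for all $i$. Put
\[
\tl(y)=(\lambda(y_i)/h_i)_i,\qquad \tp(y)=(\pi(y_i)/\sqrt{h_i})_i,
\]
and let $\Delta$ be the corresponding scaling of $\Lie\bG_t$ under \eqref{eq:split}.

Consider a pair $\psi=(\psi^T,\psi^A)$, where $\psi^T$ is a real matrix acting on $\ft$, and $\psi^A\in\Hom(\bA,A')\otimes\bR$ for some $A'$. A fixed pair is a \emph{relation} for $\bx$ if
\[
\int|\psi^T\tl_v(\bx)|\,dv+\hh(\psi^A\tp(\bx))\longrightarrow0.
\]
It acts on $\Lie\bG_t$ through \eqref{eq:split}. Let $W$ be its kernel.

We use some standard consequences of the positivity of the Rosati involution. Kernels and images of real homomorphisms are images of orthogonal projectors in the real endomorphism algebra. Their dimensions are traces, so they do not depend on the complex embedding. An inequality between the Hermitian forms attached to real homomorphisms that holds on one fiber holds on all fibers, and for N\'eron--Tate heights. In particular, being a relation depends only on $W$, and we may take $\psi^T$ and $\psi^A$ to be orthogonal projectors.

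Call $\psi$ \emph{admissible} if, for every row $\chi=(\chi_i)$ of $\psi^T$, the extension class of $\chi_0$ pulls back to zero under every real homomorphism with image in $\ker\psi^A$. When $\psi^A$ is an orthogonal projector, this says that $\psi^Ap(\chi_0)=p(\chi_0)$.

\begin{lemma}\label{lem:relation}
Suppose that $\bx\in\mathbf H+\mathbf z$, where $\mathbf H$ is a sequence of subgroups of dimension at most $s$ and $\mathbf z$ is negligible. Then $\bx$ has an admissible relation with $\dim W\leq s$.
\end{lemma}

\begin{proof}
Let $\psi_n$ be the pair of orthogonal projectors with kernel $\Delta\Lie\mathbf H$, and let $\psi=\lim\psi_n$. The vector $(\tl,\tp)(\bx-\mathbf z)$ has bounded height and is killed by $\psi_n$. Hence $\psi$ is a relation.

A row $\chi_n$ of $\psi_n^T$ gives a character $\chi_n\Delta$ vanishing on the toric part of $\mathbf H$. Its extension class therefore vanishes on $\pi(\mathbf H)$. So $(p(\chi_{n,i})/h_i)_i$ is orthogonal to $\pi(\mathbf H)$, and $(p(\chi_{n,i})/\sqrt{h_i})_i$ is fixed by $\psi_n^A$. These vectors lie in a fixed finite-dimensional space and tend to $p(\chi_0)$.
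\end{proof}

Let $X_i$ be the locus of $x_i$ over $\Kb$ for $i\geq1$. For $X_0$ we use one of two conventions.
\begin{itemize}
\item[(I)] $X_0$ is the locus of $x_0$ over $\Kb$.
\item[(II)] $G_0$ is constant, and $X_0$ is the locus of $x_0$ over $k$.
\end{itemize}
For a product subgroup $\bS=\prod S_i$, put $\delta(\bS)=\sum\delta_{X_i}(S_i)$. Call the relation \emph{reduced} if
\begin{equation}\label{eq:reduced}
\delta(\bS)>\dim(W\cap\Lie\bS)\qquad\text{for every product subgroup }\bS\neq0.
\end{equation}

\begin{lemma}\label{lem:reduce}\leavevmode
\begin{enumerate}
\item There is a product subgroup $\bS$ with $\delta(\bS)\leq\dim(W\cap\Lie\bS)$ such that the image of $W$ defines a reduced relation for $\bx\bmod\bS$. This relation is admissible if $\psi$ is.
\item If $\psi$ is reduced and admissible, then $X_0$ has finite stabilizer, $\psi^T$ kills no nonzero subtorus of $G_0$, and $\psi^A$ kills no nonzero abelian subvariety of $A_0$.
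\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $\bS$ maximal subject to the inequality. Both sides are additive in towers of quotients, so the quotient satisfies \eqref{eq:reduced}. The other assertions follow from the functoriality of $\lambda$ and of extension classes.

(2) By \eqref{eq:reduced}, no nonzero subgroup $S\subset G_0$ has $\delta_{X_0}(S)=0$ or $\Lie S\subset W$. This proves the first two assertions. Suppose that $\psi^A$ kills $A'\subset A_0$. Let $T'$ be the subtorus annihilated by the characters whose extension classes are torsion on $A'$. Then $\pi^{-1}(A')/T'$ is almost split, so some subgroup $S$ has toric part $T'$ and image $A'$. By admissibility, $\psi^T$ kills $T'$. Thus $\Lie S\subset W$, and $A'=0$.
\end{proof}

\section{Tangent spaces and local masses}\label{sec:tangent}

\subsection{Products of subvarieties}

The first lemma is a form of Ax's theorem \cite{Ax72}; compare the product tangent obstruction in \cite{OAI26}.

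\begin{lemma}\label{lem:ax}
Let $Y=\prod Y_i\subset\bG$ be a product of subvarieties over an algebraically closed field of characteristic zero, and let $W\subset\Lie\bG$ be any linear subspace. Let $\bS$ be the largest product subgroup with $\Lie\bS\subset W+T_yY$ for general $y$.
\begin{enumerate}
\item The images of $W$ and $T_yY$ in $\Lie(\bG/\bS)$ meet in $0$ for general $y$.
\item $\delta_Y(\bS)\leq\dim(W\cap\Lie\bS)$.
\item If $\bS=0$ and $\theta\notin W$, then $\theta\notin W+T_yY$ for general $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may work over $\bC$. For (1), pass to the quotient, so that $\bS=0$, and suppose that $W\cap T_yY\neq0$ generically. Near a general point $y$, a logarithm of $Y$ taken modulo $W$ has constant rank and positive-dimensional fibers. Along the fiber through $y$, the space $E=W+T_{y'}Y$ is constant, because it is the inverse image of a tangent space of the image. This fiber has a positive-dimensional projection to some $Y_i$. Let $Z$ be the Zariski closure of that projection. The inclusion $T_zY_i\subset E$ is a closed condition on the smooth locus, so it holds for general $z\in Z$. The tangent spaces of $Z$ span the Lie algebra of the nonzero subgroup $S$ generated by $Z-Z$. Hence $\Lie S\subset W+T_yY$. By countability, one $S$ serves for a Zariski dense set of $y$, and then for general $y$. This contradicts $\bS=0$.

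By (1), $\Lie\bS=(W\cap\Lie\bS)+(T_yY\cap\Lie\bS)$, which gives (2). If (3) failed, replacing $W$ by $W+\bC\theta$ would leave $W+T_yY$ unchanged and contradict (1).
\end{proof}

\begin{lemma}\label{lem:immersive}
Let $\psi$ be reduced, and let $Y=\prod Y_i$, where $x_i\in Y_i\subset X_i$ are subvarieties over $\bK$. For almost all $n$, the following holds for every embedding $\Kb\to\bC$. One has $W\cap T_yY=0$ for general $y$, and each $\theta\notin W$ lies outside $W+T_yY$ for general $y$.
\end{lemma}

\begin{proof}
Otherwise choose a bad embedding for each $n$, and apply Lemma~\ref{lem:ax} over the ultrapower of $\bC$. The resulting $\bS$ is fixed. Since $Y_i$ contains $x_i$, it meets the open set where $X_i\to G_i/S_i$ has its generic fiber dimension. Hence $\delta(\bS)\leq\delta_Y(\bS)\leq\dim(W\cap\Lie\bS)$, and $\bS=0$. Parts (1) and (3) now give a contradiction.
\end{proof}

\subsection{Masses at a large scale}

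Fix a small disc $U$ in the complex base curve, with good reduction over its closure. For a sequence of extensions $F/K$ of bounded degree, let $U_F$ be the inverse image of $U$ in the curve of $F$, with the pulled-back Lebesgue measure. For an invariant holomorphic form $\alpha$ on $G_t$, let $\alpha_j$ be its component with $j$ toric factors in \eqref{eq:split}, and put $\alpha^{(h)}=\sum_jh^{-j/2}\alpha_j$.

\begin{lemma}\label{lem:mass}
Let $h\to\infty$. Let $Y\subset G$ have dimension $u$ and be defined over the algebraic closure in $\bK$ of the ring of sequences in $k[t]$ of degree $O(h)$. For a suitable field of definition $F$ of bounded degree, there are semipositive Hermitian forms $Q_t$ on $\bigwedge^u(\Lie G_t)^*$, for $t\in U_F$, with the following properties.
\begin{enumerate}
\item Each $Q_t$ belongs to one of finitely many fixed continuous families over $\overline U$.
\item For almost every $t$, $Q_t(\alpha)=0$ implies $\alpha|_{Y_t}=0$.
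\item For every $\epsilon>0$, there are a fixed $R$ and a set $\mathcal C\subset\ft$ of at most $R$ points, depending on $n$, as follows. For $t$ outside a set of measure $\epsilon$, there is a subset $Y_t^\flat\subset Y_t$ on which $\operatorname{dist}(\lambda,\mathcal C)\leq Rh$, and
\[
\Bigl|\int_{Y_t^\flat}|\alpha^{(h)}|^2-Q_t(\alpha)\Bigr|\leq\epsilon|\alpha|^2\qquad\text{for all }\alpha.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $u$. Over the given algebraically closed field, resolve $Y$ and compactify it with a normal crossing boundary. Near a general point of a boundary component $E=\{z=0\}$, the map to $G$ is $e(z)+y'$, where $e$ is a fixed cocharacter and $y'$ is regular. So $\alpha$ pulls back to
\begin{equation}\label{eq:residue}
y'^*\alpha+\frac{dz}z\wedge y'^*(\iota_e\alpha).
\end{equation}
For $e\neq0$, let $Y_E$ be the closure of the image of $E$ in $G/e(\Gm)$. The contraction $\iota_e\alpha$ descends to this quotient. Put
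\[
Q_t(\alpha)=\int_{Y_t}|\alpha_0|^2+\sum_Ec_E\,Q_{Y_E,t}(\iota_e\alpha).
\]
The sum is over those $E$ with $e\neq0$ and $\dim Y_E=u-1$, and the fixed constants $c_E>0$ are specified below. The first term depends only on $\pi_*[Y_t]\in H_{2u}(A_t,\bZ)$. This class is effective of bounded degree, so it takes finitely many values. This proves (1).

Suppose that $Q_t(\alpha)=0$. By induction all residues in \eqref{eq:residue} vanish, so $\alpha$ is holomorphic on the compactification. Also $\alpha_0|_{Y_t}=0$. Thus $\alpha=\sum_j\partial\lambda_j\wedge\gamma_j$ on $Y_t$, with $\gamma_j$ invariant and holomorphic, and $\alpha\wedge\bar\alpha=\sum_jd(\lambda_j\gamma_j\wedge\bar\alpha)$. Here $\lambda_j$ and $\gamma_j$ have only logarithmic singularities and $\bar\alpha$ is smooth. Stokes' formula therefore has no boundary term, and $\alpha|_{Y_t}=0$. This proves (2).

For (3), we realize each term of $Q_t$ on a separate region. The first term is zero unless $\pi|_Y$ is generically finite. Assume this, and let $\omega$ be the pullback of the polarization form. We claim that, outside a set of arbitrarily small measure for $dt\otimes\omega^u$, the function $\lambda$ is within $O(h)$ of boundedly many points and its fiberwise gradient for $\omega$ is $O(1)$.

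Cover the abelian scheme over $\overline U$ by finitely many relatively compact subsets of affine charts that trivialize $G$. On each, a coordinate of $\lambda$ is $\log|f|$ plus a fixed smooth function, with $f$ a fixed rational function. Moreover $\omega^u$ is at most a constant times the sum of the pullbacks of Lebesgue measure by the $u$-tuples $a$ of affine coordinates, and the $da$ are bounded for $\omega$. So it suffices to prove the claim for the algebraic function $f$ of $(t,a)$ on a bounded subset of $\bC^{1+u}$.

This function satisfies an equation of bounded degree in $a,f$ and of degree $O(h)$ in $t$. Let $\varphi_j$ be the logarithm of the modulus of the product of its leading coefficient and its $j$ largest roots. This is a plurisubharmonic function, bounded above by $O(h)\log^+|t|+O(1)\log^+|a|+O_n(1)$. Plurisubharmonic functions of given logarithmic growth are bounded in $W^{1,1}_{\mathrm{loc}}$ modulo constants. Hence $\varphi_j/h$ has bounded mean oscillation, and $\nabla_a\varphi_j$ is bounded in $L^1_{\mathrm{loc}}$ uniformly in $t$. Almost everywhere, $\log|f|$ and its gradient agree with some $\varphi_j-\varphi_{j-1}$ and its gradient. Chebyshev's inequality proves the claim. On the region so obtained, $\alpha^{(h)}-\alpha_0=O(h^{-1/2})|\alpha|$ in the metric $\omega$. This realizes the first term.

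For the term of $E$, fix $n$ and a linear form $e^*$ with $e^*(e)=1$. Remove a set of very small measure from $Y_{E,t}^\flat$, so that its inverse image $P\subset E_t$ is relatively compact in the locus where \eqref{eq:residue} holds. In a tubular neighborhood, take the points above $P$ with $M\leq-e^*\lambda\leq M+h$. The length $h$ of this interval cancels the factor $h^{-1/2}$ in the polar term of $\alpha^{(h)}$. As $M\to\infty$, the integral of $|\alpha^{(h)}|^2$ therefore tends to $c_E$ times the integral of $|(\iota_e\alpha)^{(h)}|^2$ over the chosen part of $Y_{E,t}^\flat$. Here $c_E$ is a universal multiple of $\deg(E/Y_E)$. Both $e^*\lambda$ and $\lambda\bmod e$ lie within $O(h)$ of boundedly many points. Finally, choose $M$ so large that, outside a small set of $t$, the errors are small and all the regions are disjoint.
\end{proof}

For $1\leq i\leq m$, let $Y_i\subset G_i$ satisfy the hypothesis of Lemma~\ref{lem:mass} with $h=h_i$. Put
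\[
Y'=\prod_{i\geq1}Y_i,\qquad u_i=\dim Y_i,\qquad V=\prod_ih_i^{-u_i}.
\]
A Hermitian form $\mathcal H$ on $\bigwedge^{\dim Y'}\Lie\prod_{i\geq1}G_{i,t}$ defines a density $\mathcal H(\tau')$ on $Y_t'$, by evaluation on tangent multivectors $\tau'$.

\begin{corollary}\label{cor:mass}
Let $(\mathcal H_t)$ be a fixed continuous family of semipositive forms over $\overline U$. Suppose that $\mathcal H_t(\tau')$ is not identically zero on $Y_t'$ for almost every $t\in U_F$. Then there are a fixed $R$ and a point $c$, depending on $n$, such that
\[
\int_{U_F}\int_{Y_t'\cap\{|\tl-c|\leq R\}}\mathcal H_t(\Delta\tau')\gtrsim V.
\]
\end{corollary}

\begin{proof}
Write $\mathcal H_t=\sum_\alpha|\alpha|^2$, and keep only the components of multidegree $(u_i)$. By Lemma~\ref{lem:mass}(2), the number $\sum_\alpha(\bigotimes_iQ_{i,t})(\alpha)$ is positive almost everywhere. By (1), it is a value of one of finitely many fixed functions on $U$. So it exceeds a fixed positive constant on half of $U_F$. On the $i$th factor, $\Delta^*\alpha=h_i^{-u_i/2}\alpha^{(h_i)}$. Apply (3) with $\epsilon$ small, and integrate over $\prod Y_{i,t}^\flat$. One of the boundedly many tuples of centers receives a fixed proportion of the total.
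\end{proof}

\section{A Vojta inequality at several scales}\label{sec:vojta}

\subsection{Coefficient rings}

Let $\bx$ be a scaled point, with convention (I) or (II). Choose a finite algebraically independent tuple $\bw$ in $k$ such that all the fixed data are defined over a finite extension $K_0$ of $\bQ(\bw,t)$. This includes the $X_i$ and the endomorphisms of $\bA$. In case (II), we require $G_0$, its data and $X_0$ to be defined over $\overline{\bQ(\bw)}$.

For an integer polynomial $P$, let $\|P\|$ be its maximum modulus on the unit torus, and put
\[
\sigma(P)=\deg_\bw P+\deg_tP+\log\|P\|.
\]
Let $R_i\subset\bK$ be the ring of sequences $P\in\bZ[\bw,t]$ with
\[
\sigma(P)=O(h_i)\quad\text{in case (I)},\qquad
\sigma(P)=O(h_i),\ \ \deg_tP=o(h_i)\quad\text{in case (II)}.
\]
Let $\bF_i$ be the algebraic closure of its fraction field, and let $Y_i\subset X_i$ be the locus of $x_i$ over $\bF_i$. Only finitely many polynomials have $\sigma$ below a given bound. Thus $R_0$ is $\bZ[\bw,t]$ or $\bZ[\bw]$, and in both cases $Y_0=X_0$ is fixed. The results of Section~\ref{sec:tangent} apply to $Y=X_0\times Y'$. Put $u=\dim Y$.

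Choose a transcendence basis $\xi_i$ of $\bF_i(Y_i)/\bF_i$ among the affine coordinates. Then $\xi=(\xi_i)$ is \'etale at $\bx$, and the entries of $\xi_i(\bx)$ are algebraically independent over $R_i$. Give a multi-index $\nu=(\nu_i)$ the weight $\sum_i|\nu_i|h_i$. The \emph{order} of a function at $\bx$ is the least weight occurring in its Taylor series in $\xi-\xi(\bx)$.

\subsection{The product estimate}

We prove the form of Faltings' product theorem that we need. The perturbation of the resultant is Canny's device \cite{Can90}.

\begin{lemma}\label{lem:roth}
Let $D/h_m\to\infty$. Let $P\in\bZ[\bw,t,\xi]$ be nonzero, with $\sigma(P)=O(D)$ and $\deg_{\xi_i}P=O(D/h_i)$. In case \textup{(II)}, assume also that $\deg_tP=o(D)$. Then $P$ has order $o(D)$ at $\bx$.
\end{lemma}

\begin{proof}
List the variables $\xi$ as $z_1,\dots,z_u$, and let $h(l)$ be the scale of $z_l$. Choose integers $d_l\geq\deg_{z_l}P$ of the order of $D/h(l)$. Suppose that the order of $P$ exceeds $u\epsilon D$ for a fixed $\epsilon>0$.

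For $0\leq j\leq u$, let $Z_j$ be the common zero set of the divided derivatives of $P$ of weight at most $j\epsilon D$. Choose a decreasing chain of components of these sets through $\xi(\bx)$. Their dimensions are less than $u$, so some $Z_j$ and $Z_{j+1}$ share a component $Z\ni\xi(\bx)$. Choose a minimal set of variables that is algebraically dependent on $Z$. Let $Q\in\bZ[\bw,t,z]$ be the irreducible relation between them, and let $z_p$ be one of them of least scale. Extend the others to a transcendence basis on $Z$. Let $J\ni p$ index the remaining variables, and put $c=|J|$.

Treat the transcendence basis as parameters. A generic point $\zeta$ of $Z$ is then an isolated zero of $c$ generic linear combinations $P_1,\dots,P_c$ of the equations of $Z_j$. Each $P_a$ has order greater than $\epsilon D$ at $\zeta$. Counting monomials of smaller weight shows that the intersection multiplicity $\mu$ at $\zeta$ satisfies $\mu\gtrsim\prod_{l\in J}d_l$.

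Let $P_a'$ be generic polynomials in the $z_l$, $l\in J$, of degrees $d_l$. Let $\mathcal R\neq0$ be the resultant of the $P_a+\varepsilon P_a'$ with respect to the variables indexed by $J\setminus\{p\}$. All the generic coefficients, and $\varepsilon$, are indeterminates. The universal resultant has total degree $d_*=c!\prod_{l\in J\setminus\{p\}}d_l$. Its coefficients are at most $(\prod_l(d_l+1))^{d_*}$ in modulus \cite[Theorem~1.1]{Som04}. Thus the lowest nonzero coefficient $\mathcal R_0$ of $\mathcal R$ in $\varepsilon$ has $\log\|\mathcal R_0\|=O(d_*D)$.

As $\varepsilon\to0$, exactly $\mu$ zeros of the perturbed system tend to $\zeta$. Their $z_p$-coordinates are distinct, since the system is generic, and they are roots of $\mathcal R$. Hence $Q^\mu$ divides $\mathcal R_0$, and it does so over $\bZ$ by Gauss's lemma. Since $d_*/\mu=O(h(p)/D)$, comparing degrees gives
\[
\deg_{z_l}Q=O(h(p)/h(l)),\qquad \deg_\bw Q=O(h(p)),\qquad \deg_tQ=O(h(p)\deg_tP/D).
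\]
Let $i$ be the index with $h_i=h(p)$. By the choice of $p$, the polynomial $Q$ involves only the block $\xi_i$, and has bounded degree in it. The logarithmic Mahler measure $\mathrm m$ is additive, and it is nonnegative on nonzero integer polynomials. So $\mathrm m(Q)\leq\mu^{-1}\log\|\mathcal R_0\|=O(h_i)$. Also $\log\|Q\|$ is at most $\mathrm m(Q)$ plus the sum of the partial degrees. Therefore $Q$ is a nonzero polynomial over $R_i$ vanishing at $\xi_i(\bx)$, a contradiction.
\end{proof}

\subsection{Tame tuples}

Let $F_0$ be a field of definition of the $Y_i$ of bounded degree over $K_0$, and put $E=F_0(Y)$. This field has bounded degree over $\bQ(\bw,t,\xi)$. Call $f\in E$ \emph{integral} if it is integral over $\bZ[\bw,t,\xi]$. Such an $f$ is regular at $\bx$. Let $\|f\|$ be the maximum modulus of its conjugates over the unit torus. For each variable $y$, let $\deg_yf$ be the largest order of growth of its conjugates at $y=\infty$. These quantities obey the usual bounds for sums and products, and they control traces and norms. They extend $\sigma$ to integral elements.

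Choose a power $h_*$ of $4$ with $h_m=o(h_*)$. Given $r_{i,v}\geq0$, let $\cO_v$ be the ring of series $\sum c_\nu(\xi-\xi(\bx))^\nu$ with $\log|c_\nu|_v\leq\sum_i|\nu_i|r_{i,v}$. A tuple $f$ in $E$ of bounded length is \emph{tame} if it satisfies the following after multiplication by a common factor.
\begin{itemize}
\item[(T1)] Its entries are integral, with $\sigma=O(h_*)$ and $\deg_{\xi_i}=O(h_*/h_i)$. In case (II), also $\deg_t=o(h_*)$.
\item[(T2)] One has $f(\bx)\neq0$. For some $r_{i,v}$ with $\int r_{i,v}\,dv=O(h_i)$, all the ratios $f_{\alpha'}/f_\alpha$ lie in $\cO_v$ whenever $|f_\alpha(\bx)|_v$ is maximal.
\end{itemize}
Segre products of tame tuples are tame.

\begin{lemma}\label{lem:tame}
The following tuples are tame.
\begin{enumerate}
\item Tuples of bounded length of Laurent monomials in finitely many nonzero elements of the fields $E\cap\bF_i(Y_i)$, with exponents $O(h_*/h_i)$ in the $i$th field.
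\item Homogeneous coordinates of the morphism $\phi=\sqrt{h_*}\,\psi'\tp$, for a fixed $\psi'\in\Hom(\bA,\bA^2)[1/2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An element $y\neq0$ of $\bF_i(Y_i)$ is a quotient of two elements integral over $R_i[\xi_i]$. Clearing denominators gives (T1). Since $x_i$ is generic over $\bF_i$, we have $y(\bx)\neq0$, and $y/y(\bx)$ is a simple root at $\bx$ of an equation of bounded degree and height $O(h_i)$. Center this equation at $\bx$ and at the root, and make its derivative there equal to $1$. Let $q$ be its coefficient vector. Solving recursively gives Eisenstein's bound $|c_\nu|_v\leq|q|_v^{2|\nu|}$. So $y/y(\bx)$ is a unit of $\cO_v$ if $r_{i,v}\geq2\log|q|_v$. This gives (T2).

(2) The map $\phi$ consists of $j_i$ duplications on $A_i$, with $4^{j_i}=O(h_*/h_i)$, followed by a fixed homomorphism. Start with homogeneous coordinates on $A_i$ that are integral over $R_i[\xi_i]$. A duplication multiplies $\sigma$ and each degree by at most $4$, up to an additive constant. This constant is zero for the degrees in $\xi$, and for $\deg_t$ on a constant factor. Then apply one of finitely many formulas for the fixed homomorphism, chosen to be valid at our point. This gives (T1).

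For (T2), let $y$ be the affine coordinates of $\phi$ in a chart where $y(\bx)$ is $v$-integral. The $dy$ are combinations of invariant forms, with fixed polynomials in $y$ as coefficients. An invariant form pulls back to $\sum_i2^{j_i}\sum_la_{il}\,d\xi_{il}$, where the $a_{il}$ are fixed $\Kb$-linear combinations of finitely many elements of $\bF_i(Y_i)$. Note that $|2|_v=1$. Use part (1), and increase $r_{i,v}$ by the local sizes of these elements and of the fixed coefficients. Then the derivations $\varpi_i\,\partial/\partial\xi_{il}$, where $\log|\varpi_i|_v=-r_{i,v}$, preserve $\cO_v[y]$. The elements of this ring are $v$-integral at $\bx$, and factorials are units. Hence $y\in\cO_v$.
\end{proof}

\subsection{The inequality}

Put $\mathfrak o=\bZ[\bw]$ in case (I) and $\mathfrak o=\bZ[\bw,t]$ in case (II), and let $k'$ be its fraction field. Divisors and volumes are taken on sufficiently high smooth projective models of $E/k'$. Thus we use the total space of $Y$ over the base curve in case (I), and $Y$ itself in case (II). A tuple $f$ defines a base-point-free divisor $D_f=-\min_\alpha\operatorname{div}f_\alpha$. For tame tuples $f,g$, call $\cL=(D_f-D_g)/h_*$ a \emph{tame divisor}, and put
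\[
h_\cL(\bx)=\bigl(h(f(\bx))-h(g(\bx))\bigr)/h_*.
\]

\begin{proposition}\label{prop:vojta}
Suppose that $E/k'$ is transcendental. If $\cL$ is tame and $\vol(\cL)\gtrsim V$, then $h_\cL(\bx)\geq-o(1)$.
\end{proposition}

\begin{proof}
Assume that $g_0(\bx)\neq0$. For each $n$ there is $d_0$ such that, for all $d\geq d_0$, the space $H^0(dD_f)$ has a basis of elements $\theta_lf^\alpha$ with $|\alpha|=d-d_0$. Here $(\theta_l)$ is a basis of $H^0(d_0D_f)$. Choose $\theta\neq0$ such that each $\theta\theta_l$ is integral and is a polynomial in the affine coordinates of the $Y_i$. We take $d$ very large in terms of $n$, so that terms $O_n(\log d)$ are negligible. Put $D=dh_*$.

We seek $\mathfrak o$-linear combinations $\Phi_\gamma$ of the elements $\theta\theta_lf^\alpha$, one for each entry $g_\gamma$, such that
\[
\Phi_\gamma g_0^d=\Phi_0g_\gamma^d.
\]
Each $r\in H^0(d(D_f-D_g))$ gives a solution $\Phi_\gamma=\theta rg_\gamma^d$ over $k'$. By (T1), $\vol(D_f/h_*)=O(V)$. Hence the dimension of the solution space is at least a fixed positive proportion of the number of unknowns.

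Take traces against a basis of $E$ over $\bQ(\bw,t,\xi)$ consisting of integral elements, and compare coefficients. This gives linear equations over $\mathfrak o$ with $\sigma=O(D)$ and $\deg_t=o(D)$. Give the unknowns degree $C_0(e+1)$ in each variable of $\mathfrak o$, where $e$ is the degree of the equations in that variable and $C_0$ is a large fixed constant. The resulting system over $\bZ$ still has a solution space of positive proportion. Siegel's lemma gives a nonzero solution whose coefficients in $\mathfrak o$ have $\sigma=O(D)$ and $\deg_t=o(D)$.

Then $\Phi_0\neq0$, and its norm $P\in\bZ[\bw,t,\xi]$ satisfies the hypotheses of Lemma~\ref{lem:roth}. The quotient $P/\Phi_0$ is integral, hence regular at $\bx$. So $\Phi=\Phi_0/g_0^d$ has order $o(D)$. Let $c_\nu\neq0$ be a Taylor coefficient of $\Phi$ of least weight.

At a place $v$, choose entries $f_a$ and $g_\gamma$ of maximal absolute value at $\bx$, and write
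\[
\Phi=\frac{f_a^{d-d_0}}{g_\gamma^d}\cdot\frac{\Phi_\gamma}{f_a^{d-d_0}}.
\]
The first factor is invertible at $\bx$, so it multiplies the coefficients of least weight by its value there. The second is controlled by (T2). Summing the resulting bounds over $v$ gives
\[
0=\int\log|c_\nu|_v\,dv\leq d\,h(f(\bx))-d\,h(g(\bx))+O\Bigl(\sum_i|\nu_i|h_i\Bigr)+o(D)+O_n(1).
\]
Divide by $D$.
\end{proof}

\section{Two volume estimates}\label{sec:volumes}

\subsection{The auxiliary divisor}

We use two facts about a $\bQ$-divisor $\cL$ on a smooth complex projective variety of dimension $e$. First, if $\Theta$ is a closed positive current in $c_1(\cL)$, then
\begin{equation}\label{eq:boucksom}
\vol(\cL)\geq\int\Theta_{\mathrm{ac}}^e
\end{equation}
by Boucksom \cite[Theorem~1.2]{Bou02}. For a tame divisor, any plurisubharmonic function on a Zariski open set that is at most $(\ell_f-\ell_g)/h_*+O_n(1)$ gives such a current. Second, if $D$ is a very general member of a base-point-free system, the restriction exact sequences give
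\begin{equation}\label{eq:subtract}
\vol(\cL-\epsilon D)\geq\vol(\cL)-e\,\epsilon\vol(\cL|_D).
\end{equation}
We apply both on one complex component of the model. Its volume is a lower bound for the volume over $k'$.

Let $\psi$ be a reduced relation given by orthogonal projectors. Let $C\geq1$ be a power of $2$, and let $0<\eta\leq C^{-2}$. In this section, numbered constants are independent of $n$, $C$ and $\eta$. Choose an injective pair $\psi'$ with coefficients in $\bZ[1/2]$ such that, on both the toric and the abelian part,
\[
|\psi y|\leq|\psi'y|\leq2|\psi y|+\eta|y|.
\]
For this, adjoin a small multiple of the identity to a close approximation of $\frac32\psi$. Choose $j$ with $2^{-j}\leq\eta$, and put
\[
\phi=\sqrt{h_*}\,\psi'^A\tp,\qquad \ell=|\psi'^T\tl^{(j)}|+Ch_*^{-1}\ell_\phi.
\]
For tuples $a,b$ we have $|\ell_a-\ell_b|=2\ell_{a\cup b}-\ell_a-\ell_b$. By Lemma~\ref{lem:tame}, it follows that $\ell=(\ell_f-\ell_g)/h_*$ for tame $f,g$. Let $\cL$ be the associated divisor. Since $\psi$ is a relation, \eqref{eq:tate} gives
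\begin{equation}\label{eq:small}
h_\cL(\bx)\leq C_1C\eta.
\end{equation}

Let $L_i$ be very ample on the standard compactification of $G_i$, with coordinates over $k$ for $i=0$ in case (II). Put $\cN=\sum_ih_i^{-1}L_i$. Let $\cN_\psi$ be the nef class of the form $|\psi^Ad\tp|^2$. On $Y$ we have
\begin{equation}\label{eq:upper}
\cL\leq C_1\cN+8C\cN_\psi,\qquad \cN_\psi\leq C_1\cN,\qquad \cN^u\leq C_1V.
\end{equation}

Finally, put $\rho(y)=\sum_l(1+y_l^2)^{1/2}$. For $c\in\ft$, put
\[
\varphi=\rho\bigl(\psi^T(\tl-c)\bigr)+Ch_*^{-1}\widehat\ell_\phi.
\]
By \eqref{eq:tate}, $\varphi\leq\ell+C_1\eta\,\ell_{\mathbf b}+O_n(1)$.

\subsection{A constant bounded factor}

\begin{proposition}\label{prop:constant}
In case \textup{(II)}, a scaled point with a reduced relation is negligible.
\end{proposition}

\begin{proof}
If $u=0$, then $x_i$ is defined over $\bF_i$ and has height $o(h_i)$. Let $u>0$, and take $C=1$. On a fiber $Y_t$, the function $\lambda$ is pluriharmonic, so $\varphi$ is plurisubharmonic. Where $\tl-c$ is bounded, $dd^c\varphi$ is at least a fixed positive multiple of $|\psi\Delta(\cdot)|^2$.

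Choose a small coordinate ball $\mathbb B$ in the smooth locus of $X_0$, with holomorphic tangent multivector $\tau_0$. Put
\[
\mathcal H_t(\tau')=\int_{\mathbb B}|\psi(\tau_0\wedge\tau')|^2.
\]
By Lemma~\ref{lem:immersive}, this is not identically zero on $Y_t'$. Corollary~\ref{cor:mass} supplies $c$ and a very general $t$ with $\int_{Y_t}(dd^c\varphi)^u\geq c_1V$.

By \eqref{eq:boucksom}, \eqref{eq:subtract} and \eqref{eq:upper}, there is a dyadic $c_2>0$ with $\vol(\cL-c_2\cN)\geq c_1V/2$. This divisor is tame. Proposition~\ref{prop:vojta} and \eqref{eq:small} give
\[
c_2\sum_ih(x_i)/h_i\leq C_1\eta+o(1).
\]
Let $\eta\to0$. For $i=0$ the coordinates are constant, so $h(x_0)\to0$ implies $\hh(x_0)\to0$.
\end{proof}

\subsection{Constancy of the bounded factor}

\begin{proposition}\label{prop:KS}
In case \textup{(I)}, let $\psi$ be reduced and admissible. Then the subgroup $G^c\subset G_0$ generated by $X_0-X_0$ is constant.
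\end{proposition}

\begin{proof}
Suppose that $G^c$ is not constant.

\emph{Step 1: choice of the complex embedding.} We find an embedding $k\to\bC$ and a disc $U$ such that
\begin{equation}\label{eq:kappa}
\kappa_t(\Lie G_t^c)\not\subset W\qquad(t\in U).
\end{equation}
First suppose that $\pi(G^c)$ contains a nonconstant simple abelian variety $A'$. The simple factors of $\End(A')\otimes\bR$ correspond to the embeddings $w:E_0\to\bR$ of the maximal totally real subfield $E_0$ of the center. Let $e_w$ be their idempotents. By Lemma~\ref{lem:reduce}(2), $\psi^Ae_w\neq0$ for some $w$. The Kodaira--Spencer map of $A'$ is nonzero, algebraic and $E_0$-linear. It is therefore nonzero on the eigenspace of some embedding $E_0\to k$. Choose $k\to\bC$ so that this embedding becomes $w$. For general $t$, the image of $e_w\kappa_t$ is a nonzero module over the corresponding simple factor, hence a faithful one. So $\psi^A$ does not kill it.

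Otherwise the abelian quotient of $G^c$ is constant. The real characters of its torus whose extension classes have zero derivative form a proper rational subspace. Indeed, modulo constants these classes are homomorphisms from the Jacobian of the base curve, and real homomorphisms are determined by their differentials. Since $\psi^T$ kills no nonzero subtorus, one of its rows $\chi$ restricts to a character outside this subspace. Then $\chi\kappa_t\neq0$ for general $t$. This proves \eqref{eq:kappa}.

\emph{Step 2: a positive current on the total space.} Let $\chi$ be a row of $\psi^T$. By \eqref{eq:curv} and admissibility,
\[
dd^c(\chi\tl)=2\operatorname{Re}\langle\psi^A\nabla\tp,\nabla p(\chi_0)\rangle
+2\sum_{i\geq1}h_i^{-1/2}\operatorname{Re}\langle\nabla\tp,\nabla p(\chi_i)\rangle.
\]
Let $p_1,p_2,\dots$ be fixed points spanning the image of $p$, and put $|\nabla p|^2=\sum_a|\nabla p_a|^2$. Since $\psi'^A$ is injective, the sum over the rows of the absolute values of these forms is at most
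\[
C_2|\psi'^A\nabla\tp|\,|\nabla p|\leq\frac C2|\psi'^A\nabla\tp|^2+\frac{C_2^2}{2C}|\nabla p|^2.
\]
The first partial derivatives of $\rho$ are bounded by $1$. Hence the function
\[
\varphi'=\varphi+\frac{C_2^2}{2C}\sum_a\widehat\ell_{p_a}
\]
is plurisubharmonic on a Zariski open subset of the total space. It defines a positive current in the class of the tame divisor $\cL'=\cL+(C_3/C)D_{\mathbf b}$, for a suitable integer $C_3$. Where $|\tl-c|\leq R$, we have
\begin{equation}\label{eq:hess}
dd^c\varphi'\geq c(R)\,|\psi^T\Delta\nabla|^2+\frac C2|\psi^A\Delta\nabla|^2,
\end{equation}
with $c(R)>0$ depending only on $R$.

\emph{Step 3: the volume.} Let $l$ be the numerical dimension of $\cN_\psi$ on $Y$. It is the generic rank of $\psi^A$ on $TY_t$, because $\Delta$ preserves the abelian projection of a product of tangent spaces. Let $\alpha$ run through the wedge products of $u+1$ coordinates of $\psi$, at least $l$ of which are abelian. By \eqref{eq:hess} and the Cauchy--Binet formula,
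\[
(dd^c\varphi')^{u+1}\geq c'(R)\,C^l\sum_\alpha|\alpha\circ\Delta\nabla|^2\qquad\text{where }|\tl-c|\leq R.
\]

Shrink $U$, and choose a relatively compact chart $U\times\mathbb B$ in the total space of $X_0$. Let $z(y)$ be a logarithm on it, and let $\tau_0(y)$ be the vertical tangent multivector, for $y\in\mathbb B$. Fix $t$ and a point of $Y_t'$. The image of the top tangent multivector under $\Delta\nabla$ has the form
\[
\bigl(\zeta(y)-\kappa_t(z(y))\bigr)\wedge\tau_0(y)\wedge\Delta\tau',
\]
where $\zeta$ is holomorphic in $y$. The motion of $Y_t'$ with $t$, over which we have no control, contributes only to $\zeta$. Let $\mathcal P$ be the orthogonal projection of $L^2(\mathbb B)$ onto the complement of the holomorphic functions, and put
\[
\mathcal H_t(\tau')=\sum_\alpha\bigl\|\mathcal P\,\alpha(\kappa_t(z)\wedge\tau_0\wedge\tau')\bigr\|^2.
\]
This is a fixed continuous family of Hermitian forms. Since $\mathcal P$ kills the contribution of $\zeta$,
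\[
\int_{\mathbb B}\sum_\alpha|\alpha\circ\Delta\nabla|^2\geq\mathcal H_t(\Delta\tau').
\]

Suppose that $\mathcal H_t$ vanishes on all tangent multivectors $\tau'$ of $Y_t'$, for a very general $t$. Applying $\bar\partial$ gives $\alpha(\kappa_t(\partial_az(y))\wedge\tau_0(y)\wedge\tau')=0$ for each coordinate derivative $\partial_a$. The first factor is antiholomorphic in $y$ and the second is holomorphic. So the identity persists when they are evaluated at independent points. The vectors $\partial_az(y)$ span $\Lie G_t^c$. Hence $\alpha(\theta\wedge\tau_0\wedge\tau')=0$ for all $\alpha$ and all $\theta\in\kappa_t(\Lie G_t^c)$. By \eqref{eq:kappa}, we may take $\theta\notin W$. Lemma~\ref{lem:immersive} then shows that $\psi$ has rank $u+1$ on $\bC\theta+TY_t$ at a general point. The rank of $\psi^A$ there is at least $l$. So some $\alpha$ does not vanish, a contradiction.

Corollary~\ref{cor:mass} and \eqref{eq:boucksom} now give $\vol(\cL')\geq c_3C^lV$.

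\emph{Step 4: the contradiction.} By \eqref{eq:upper}, the volume of $\cL'$ on a very general fiber of $t$ is at most $C_4C^lV$. So \eqref{eq:subtract} gives a dyadic $c_4>0$, independent of $C$, with $\vol(\cL'-c_4D_{(1,t)})\gtrsim V$. Take $\eta=C^{-2}$. Proposition~\ref{prop:vojta} and \eqref{eq:small} give
\[
c_4\leq\bigl(C_1+C_3h(\mathbf b)\bigr)/C.
\]
This is false for large $C$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Removing the translation}\label{sec:copies}

\begin{proposition}\label{prop:negligible}
In case \textup{(I)}, a scaled point with a reduced admissible relation is negligible.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:KS}, $X_0\subset c+G^c$ with $c$ fixed and $G^c$ constant. Put $\bG^c=G^c\times\prod_{i\geq1}G_i$ and $r=\dim\bG+2$. Use the product ultrafilter on tuples $(n_1,\dots,n_r)$: a set is large if it contains almost all $n_r$, for almost all $n_{r-1}$, and so on. Let $\bx^{(j)}$ be the copy of $\bx$ indexed by $n_j$. All scales of one copy are negligible beside the unbounded scales of the next. We obtain a scaled point $\bx^\sharp$ of $(\bG^c)^r$. Its bounded component is $(x_0^{(j)}-c)_j\in(G^c)^r$, and its other components are the $x_i^{(j)}$ with $i\geq1$.

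The translation $c$ cancels in differences, so $(\psi(y^{(j)}-y^{(1)}))_{j\geq2}$ is a relation for $\bx^\sharp$. Its kernel $W^\sharp$ contains $(W\cap\Lie\bG^c)^r$ with codimension at most $\dim\bG$. Use convention (II) for $\bx^\sharp$, and write $\delta^\sharp$ for the resulting function $\delta$. The locus over $k$ of the bounded component contains $(X_0-c)^r$, with codimension at most $\operatorname{trdeg}(K/k)=1$.

By Lemma~\ref{lem:reduce}(1) and Proposition~\ref{prop:constant}, $\bx^\sharp$ is negligible modulo a product subgroup $\bS$ with $\delta^\sharp(\bS)\leq\dim(W^\sharp\cap\Lie\bS)$. Let $\bS_j\subset\bG^c$ be the identity component of the $j$th projection of $\bS\cap\{y^{(1)}=\dots=y^{(j-1)}=0\}$. It is a product subgroup of $\bG$. Passing to the graded pieces of this filtration on tangent spaces gives
\[
\sum_j\delta(\bS_j)-1\leq\delta^\sharp(\bS)\leq\dim(W^\sharp\cap\Lie\bS)\leq\sum_j\dim(W\cap\Lie\bS_j)+\dim\bG.
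\]
By \eqref{eq:reduced}, at most $\dim\bG+1$ of the $\bS_j$ are nonzero. Choose $j$ with $\bS_j=0$.

At the unbounded scales this gives $\hh(x_i)=o(h_i)$. At the bounded scale, the image of $(x_0^{(1)}-c,\dots,x_0^{(j)}-c)$ has height tending to zero in a quotient of $(G^c)^j$ to which the last factor maps with finite kernel. Fix suitable $n_1,\dots,n_{j-1}$, and subtract the images for two values of $n_j$. This verifies the hypothesis of Lemma~\ref{lem:cauchy} for $x_0$. Hence $\hh(x_0-a)\to0$ for a fixed point $a$.

The relation now says that $\psi^T\lambda_v(a)=0$ for all $v$, and that $\hh(\psi^A\pi(a))=0$. The vectors $\lambda_v(a)$ are rational, so they vanish by Lemma~\ref{lem:reduce}(2). The real homomorphisms that send $\pi(a)$ to an element of height zero form a rational subspace \cite[Lemma~2.2]{Liu26}. Thus $\psi^A|_{A_0}$ is a real combination of homomorphisms with this property. Their common kernel is finite, again by Lemma~\ref{lem:reduce}(2). So $\hh(a)=0$, and $\hh(x_0)\to0$.
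\end{proof}

\subsection{Sequences near subgroups}

We now allow $K/k$ to have any transcendence degree, with $k$ still countable. The map $G/(S\cap S')^0\to G/S\times G/S'$ has finite kernel. So, for any sequence $b>0$, there is a smallest fixed subgroup modulo which a given $x\in G(\bK)$ has height $o(b)$.

\begin{proposition}\label{prop:sequence}
Let $x$ be generic in $X$, and let $b\geq1$ be a sequence. Suppose that $x-z\in\Sigma_s$ and $\hh(z)=o(b)$. Let $S$ be the smallest subgroup with $\hh(x\bmod S)=o(b)$.
\begin{enumerate}
\item $\delta_X(S)\leq s$.
\item If $G$ is almost split, there is a subgroup $H\subset S$ with $\dim H\leq s$ and $\overline{X+H}=\overline{X+S}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Restriction to a generic complete-intersection curve multiplies all heights by one constant \cite[\S4.8.2]{Liu26}. It preserves genericity, subgroups, and countability of the constant field. So we may assume that $K$ is finite over $k(t)$.

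(1) Start with $S^0=0$. If $S^j\neq S$, then $\hh(x\bmod S^j)\gtrsim b$. Let $h^j$ be a power of $4$ of the same order as this height, equal to $1$ if the height is bounded. Let $S^{j+1}\supset S^j$ be the smallest subgroup modulo which $x$ has height $o(h^j)$. Then $S^j\subsetneq S^{j+1}\subset S$, so the process ends at $S$.

The points $x\bmod S^j$, taken in reverse order, form a scaled point $\bx$. If no scale is bounded, we add the factor $G_0=0$. The image of $z$ is negligible. By Lemmas~\ref{lem:relation} and~\ref{lem:reduce} and Proposition~\ref{prop:negligible}, $\bx$ is negligible modulo a product subgroup $\bS$ with $\delta(\bS)\leq s$. By minimality, the factor of $\bS$ in $G/S^j$ contains $S^{j+1}/S^j$. Therefore
\[
\delta_X(S)=\sum_j\bigl(\delta_X(S^{j+1})-\delta_X(S^j)\bigr)\leq\delta(\bS)\leq s.
\]

(2) Let $x-z\in H_n$ with $\dim H_n\leq s$. Complete reducibility gives a projector in $\End(G)\otimes\bQ$ with image $S$. It changes $x$ by a point of height $o(b)$, so we may assume that $H_n\subset S$. We may also assume that the $H_n$ are isogenous to a fixed $H_*$. For each subgroup $S'\subset S$, part (1) applied in $G/S'$ gives
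\[
\delta_X(S)-\delta_X(S')\leq\dim\bigl((H_n+S')/S'\bigr).
\]
Embed $\Kb$ in $\bC$. Choose $e\in\Hom(H_*,S)\otimes\bR$ whose rank modulo each of the countably many $S'$ is maximal, and let $W\subset\Lie S$ be its image. Let $Y\subset S$ be the component through $0$ of $(X-y)\cap S$, for very general $y\in X$. Then $\delta_Y(S')=\delta_X(S')$ for all $S'\subset S$. The displayed inequality shows that, in every quotient $S/S'$, the image of $W$ has dimension at least the codimension of the image of $Y$. By Lemma~\ref{lem:ax}(1), $W+TY=\Lie S$ at a general point. This remains true for a rational $e'$ near $e$. Take for $H$ the image of $e'$.
\end{proof}

\subsection{Completion of the proofs}

Each proof below starts from countably many dense subsets of $X$. Replace them by countable dense subsets, and replace $k$ by a countable algebraically closed subfield over which everything is defined. We can then choose the $n$th point of a generic sequence from the $n$th set.

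\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Enumerate the subgroups with $\delta_X(S)\leq s$ as $S_1,S_2,\dots$, allowing repetitions. If the theorem fails, there are a generic sequence $x_n$ and points $z_n$ with $x_n-z_n\in\Sigma_s$ and
\[
\hh(x_n\bmod S_j)>n\,\hh(z_n)+\epsilon\qquad(j\leq n).
\]
This contradicts Proposition~\ref{prop:sequence}(1) with $b_n=1+n\,\hh(z_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a generic sequence $x\in H_n+\gamma_n+z_n$ with $\dim H_n\leq s$, $\gamma_n\in\Gamma$ and $\hh(z_n)\to0$. As in \cite{Pin05}, we adjoin generators of $\Gamma$ as coordinates. Choose $g\in\Gamma^r$ whose entries form a basis of $\Gamma\otimes\bQ$. Then $N_n\gamma_n=\phi_n(g)$ for integers $N_n\geq1$ and homomorphisms $\phi_n:G^r\to G$.

Let $G'\subset G^r$ be the smallest subgroup modulo which $g$ has height zero. By \cite{LY25}, the coset $g+G'$ is special and contains points $z_n'$ of arbitrarily small height. Choose them so that $z_n'$ and $\phi_n(z_n')$ have heights tending to zero. Then $(x,g)$ differs by a point of height $o(1)$ from a point of the identity component of
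\[
\{(y,w)\in G\times G':N_ny-\phi_n(w)\in H_n\}.
\]
This group has dimension at most $s+\dim G'$.

Let $S'$ be the smallest subgroup modulo which $(x,g)$ has height $o(1)$. It lies in $G\times G'$, and it projects onto $G'$ by minimality of $G'$. Put $S=(S'\cap G)^0$. Proposition~\ref{prop:sequence}(1) gives
\[
\delta_X(S)+\dim G'=\delta_{X\times\{g\}}(S')\leq s+\dim G'.
\]

Put $Z=\overline{X+S}$, and let $q$ be the quotient by its connected stabilizer. The map $G/S\to(G\times G^r)/S'$ has finite kernel, so $q(x)$ satisfies the hypothesis of Lemma~\ref{lem:cauchy}. Thus $q(Z)=a+Y_{\Kb}$ with $Y$ constant and $\hh(q(x)-a)\to0$. In particular, $Z$ is a translate of a special subvariety.

Suppose in addition that
\begin{equation}\label{eq:near}
\inf_{\gamma\in\Gamma}\hh(q(x-\gamma))\longrightarrow0.
\end{equation}
Then $a$ is arbitrarily close to the finite-rank division group $q(\Gamma)$. By \cite[Corollary~2.3]{Liu26}, it is the sum of a point of $q(\Gamma)$ and a point of height zero. The latter is a torsion point plus a constant point, so $Z$ is $\Gamma$-special. Condition \eqref{eq:near} is immediate for $s=0$. If $\Gamma$ is the torsion group, then $r=0$ and $S=S'$, and it holds by the definition of $S'$.
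\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Assume (1), and keep the preceding notation. By complete reducibility, there are $N\geq1$ and $\phi:G^r\to G$ such that $Ny-\phi(w)\in S$ for all $(y,w)\in S'$. Since $\Gamma$ is stable under $\End(G)$, we have $\phi(g)=N\gamma$ for some $\gamma\in\Gamma$. Then $x-\gamma$ has height $o(1)$ modulo $S$. So \eqref{eq:near} holds, and $Z$ is $\Gamma$-special.

Proposition~\ref{prop:sequence}(2) gives $H'\subset S'$ with $\dim H'\leq s+\dim G'$ such that $X\times\{g\}+H'$ is dense in $X\times\{g\}+S'$. Hence $H'$ projects onto $G'$. The subgroup $H=(H'\cap G)^0\subset S$ has dimension at most $s$, and $\delta_X(H)=\delta_X(S)$. This proves (2).

Conversely, assume (2). By \cite{LY25}, $\Gamma_\epsilon$ meets $\overline{X+H}$ in a dense set. So its image in $G/H$ meets the image of $X$ in a dense set. The inverse image of that set in $X$ is dense, and it lies in $H+\Gamma_\epsilon$.
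\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
If $X$ satisfies the hypothesis of Theorem~\ref{thm:main}, take $X$ itself. If not, the intersection lies in finitely many proper subvarieties for some $\epsilon$. Apply induction on the dimension to these, and take the least of the thresholds.
\end{proof}

\subsection{Examples}\label{sec:examples}

The first example shows that Theorem~\ref{thm:split} needs its hypothesis on $\Gamma$, and that the translation in Theorem~\ref{thm:main} cannot always be taken in $\Gamma$.

\begin{example}
Let $K=k(t)$ and $G=\Gm^2$, and put $a=t$ and $b=1-t$. Let $\Gamma$ be the division group of $\langle(a,b)\rangle$, and let $X$ be the point $x=(b^2,a)$. For $\theta\in\bQ$, put $y=ab^{-\theta}$. Modulo torsion,
\[
x\cdot(a,b)^{-\theta}=(a^{-\theta}b^2,ab^{-\theta})=(y^{-\theta},y)\cdot(b^{2-\theta^2},1).
\]
Letting $\theta\to\sqrt2$ shows that $x\in\Sigma_1+\Gamma_\epsilon$ for every $\epsilon>0$. The exponent matrix of the middle term has determinant $\theta^2-2\neq0$, so no nontrivial character takes a constant value at that point. Hence no coset of dimension at most one through $x$ is $\Gamma$-special.
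\end{example}

The second shows that a single subgroup of dimension $s$ need not suffice when $G$ is not almost split.

\begin{example}
Let $\Gamma$ be the torsion group. Let $E/k$ be an elliptic curve without complex multiplication, and let $P,Q\in E(k)$ be independent. Let $G$ be the extension of $E^3$ by $T=\Gm^2$ with classes $(P,Q,0)$ and $(0,P,Q)$. Consider the elliptic curve in $E^3$ with direction $(y_1,y_2,y_3)\in\bQ^3$. The smallest subgroup above it has toric part spanned by $(y_1,y_2)$ and $(y_2,y_3)$. So the subgroups of dimension at most two are the subtori and the groups $H_\theta$ above the directions $(1,\theta,\theta^2)$, for $\theta\in\mathbb P^1(\bQ)$.

None of these directions lies in $A'=\{y_3=2y_1\}\simeq E^2$. Take a non-isotrivial curve $C\subset A'$, and put $T_1=1\times\Gm$. Let $X$ be the inverse image in $G$ of a curve in $G/T_1$ that dominates $C$. If $\dim H\leq2$, then $A'\to E^3/\pi(H)$ has finite kernel. Since $C$ does not have dense small points, $\overline{X+H}$ is not special.

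Nevertheless, $X\cap(\Sigma_2+B_\epsilon)$ is dense for every $\epsilon>0$. The quadratic form $\hh(c_2-\sqrt2c_1)$ is a height of positive degree on $C$. So, for rational $\theta$ near $\sqrt2$, the infinitely many $c\in C$ with $c_2=\theta c_1$ modulo torsion have uniformly bounded height. Each differs from a point of $\pi(H_\theta)$ by a point $z$ of height $O(|\theta^2-2|^2)$. Such a $z$ has a small lift to $G$: lift a large multiple of bounded height, and divide. Since $T=T_1+(T\cap H_\theta)$, the fiber of $X$ over all but finitely many of these $c$ meets $H_\theta+B_\epsilon$ when $\theta$ is close to $\sqrt2$. Translating by the torsion points of $T_1$ gives a dense set.
\end{example}

\end{document}
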